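\documentclass[12pt]{article}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}

\title{Radial variation of Bloch functions \\ on sets of full dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Jones and M\"uller proved Anderson's conjecture that the derivative of a conformal map of the unit disk has finite variation along some radius. We show that the set of such radii always has Hausdorff dimension 1, and that this cannot be improved by using a finer gauge function. The result follows from a descent estimate for harmonic Bloch functions in Lipschitz domains of $\mathbb{R}^n$. The same estimate strengthens Bourgain's theorem on positive harmonic functions and shows that every analytic self-map of the disk sends many geodesic rays to quasigeodesics.
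\end{abstract}

\section{Introduction}

Let $f$ be a conformal map of the unit disk $\D$, that is, an injective analytic function. We write
$$
\mathcal A(f) = \biggl\{ \xi \in \partial \D \, : \, \int_0^1 |f''(r\xi)| \, dr < \infty \biggr\}
$$
for the set of directions in which $f'$ has finite variation. In 1971, J.~M.~Anderson \cite{anderson} conjectured that $\mathcal A(f)$ is never empty. This was proved by P.~Jones and P.~M\"uller \cite{JM} in 1997. By an example of W.~Rudin \cite{rudin}, the set $\mathcal A(f)$ may have length zero, so it is natural to ask for its Hausdorff dimension.

A theorem of J.~Bourgain \cite{bourgain1} shows that $\dim \mathcal A(f) = 1$ if $f'$ is bounded. For an arbitrary $f$, N.~Makarov \cite{makarov} showed that the larger set of directions in which $f'$ is bounded has dimension 1. The work of Jones and M\"uller left open whether $\mathcal A(f)$ itself always has dimension 1. M.~O'Neill \cite{oneill1} gave a positive answer under a non-degeneracy condition introduced by Jones \cite{jones}, which asks that every hyperbolic ball of a fixed radius contain a point where $(1-|z|)|f''/f'|$ exceeds a fixed positive constant. To our knowledge, the general case has remained open. In this paper, we settle it:

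\begin{theorem}
\label{anderson-thm}
For every conformal map $f$ of the unit disk and every arc $I \subset \partial \D$, the set $\mathcal A(f) \cap I$ has Hausdorff dimension $1$. Moreover, for every $\eta > 0$, there is a constant $C_\eta$, independent of $f$, such that the set of $\xi \in \partial \D$ with
$$
\int_r^1 |f''(s\xi)| \, ds \le C_\eta \, |f'(r\xi)| \qquad \text{for all } 0 \le r < 1
$$
has dimension at least $1 - \eta$.
\end{theorem}

The proof does not use complex analysis. By a {\em starlike Lipschitz domain} in $\mathbb{R}^n$, $n \ge 2$, we mean a domain of the form
$$
\Omega = \{ r \varrho(\theta) \theta \, : \, 0 \le r < 1, \ |\theta| = 1 \},
$$
where $\varrho$ is a Lipschitz function on the unit sphere with $0 < \varrho \le 1$. We set $\delta(z) = \dist(z, \partial \Omega)$ and denote surface balls by $\Delta(\xi, t) = \partial \Omega \cap B(\xi, t)$. A real harmonic function $u$ on $\Omega$ is a {\em Bloch function} if $\delta |\nabla u|$ is bounded.

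We say that $u: \Omega \to \mathbb{R}$ is {\em admissible} if $\delta |\nabla u| \le n$ and either $u$ or $e^u$ is harmonic. Thus, a small multiple of any Bloch function is admissible. By Harnack's inequality, so is the logarithm of any positive harmonic function. Our main estimate says that along many radii, an admissible function decreases at a rate proportional to its variation, up to a bounded error:

\begin{theorem}
\label{main-thm}
Let $\Omega \subset \mathbb{R}^n$ be a starlike Lipschitz domain. There are constants $\eps_0, C > 0$, depending only on $\Omega$, with the following property. Suppose that $u$ is admissible, $0 < \eps \le \eps_0$, $\xi_0 \in \partial \Omega$ and $0 < t_0 \le 1$. Then the set of $\xi \in \Delta(\xi_0, t_0)$ for which
\begin{equation}
\label{eq:main}
u(s\xi) - u(r\xi) \, \le \, - \eps \int_r^s |\nabla u(t\xi)| \, dt + \frac{C}{\eps^2}, \qquad 1 - t_0 \le r < s < 1,
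\end{equation}
has Hausdorff dimension at least $n - 1 - C\eps^2$.
\end{theorem}

The following remarks place the theorem in context and record some consequences.

\begin{enumerate}[wide]

\item {\bf Bloch functions.} Jones and M\"uller deduced Anderson's conjecture from an inequality of the form (\ref{eq:main}), with $r = 0$, for some point $\xi$ of the unit circle. P.~M\"uller and K.~Riegler \cite{MR1} extended this to the unit ball of $\mathbb{R}^n$, where they obtained a radius along which $e^u$ has finite variation. Theorem \ref{main-thm} gives:

\begin{corollary}
\label{bloch-cor}
If $u$ is a Bloch function on a starlike Lipschitz domain $\Omega \subset \mathbb{R}^n$, then the set of $\xi \in \partial \Omega$ with $\int_0^1 e^{u(r\xi)} |\nabla u(r\xi)| \, dr < \infty$ has dimension $n-1$ in every surface ball.
\end{corollary}

\item {\bf Positive harmonic functions.} Bourgain \cite{bourgain2} proved that a positive harmonic function on the disk has finite variation along some radius. His theorem was extended to half-spaces by O'Neill \cite{oneill2} and to $C^2$ domains by P.~Mozolyako and V.~Havin \cite{MH}. Lipschitz domains are treated in \cite{MR2, FMR, fromherz}, and \cite{FMR} contains estimates for the dimension of the set of good boundary points. We obtain the largest possible dimension, together with a bound which holds from every starting point on the radius:

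\begin{corollary}
\label{positive-cor}
If $v$ is a positive harmonic function on a starlike Lipschitz domain $\Omega \subset \mathbb{R}^n$, then the set of $\xi \in \partial \Omega$ with $\int_0^1 |\nabla v(r\xi)| \, dr < \infty$ has dimension $n-1$ in every surface ball. For every $\eta > 0$, there is a constant $C = C(\Omega, \eta)$ such that
$$
\int_r^1 |\nabla v(s\xi)| \, ds \le C \, v(r\xi) \qquad \text{for all } 0 \le r < 1
$$
on a set of dimension at least $n - 1 - \eta$.
\end{corollary}

Near each of its boundary points, a Lipschitz domain shares a surface ball with a starlike Lipschitz subdomain. Admissible functions remain admissible when restricted to subdomains, so our results apply locally in any Lipschitz domain.

\item {\bf Self-maps of the disk.} Let $d_h$ be the distance in the hyperbolic metric $2|dz|/(1-|z|^2)$. O.~Ivrii and A.~Nicolau \cite{IN} say that an analytic map $F: \D \to \D$ has {\em bounded compression} if the images of hyperbolic balls of radius 1 have hyperbolic diameter bounded below. They showed that this happens exactly when every point emits a geodesic ray on which $F$ is a quasi-isometric embedding, with uniform constants. If the image of the ray is parametrized by arclength, then no hypothesis on $F$ is needed:

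\begin{corollary}
\label{selfmap-cor}
There are absolute constants $\eps_0, C > 0$ such that the following holds for every analytic map $F: \D \to \D$, every $z \in \D$ and every $0 < \eps \le \eps_0$. The endpoints of the geodesic rays $\gamma$ from $z$ which satisfy
$$
d_h(F(z_1), F(z_2)) \, \ge \, \eps \int_{[z_1, z_2]} \frac{2|F'(w)|}{1-|F(w)|^2} \, |dw| - \frac{C}{\eps^2}, \qquad z_1, z_2 \in \gamma,
$$
form a set of dimension at least $1 - C\eps^2$. Here, $[z_1, z_2]$ is the geodesic segment.
\end{corollary}

\item {\bf Sharpness.} Neither the exponent in the dimension bound nor the conclusion of Theorem \ref{anderson-thm} can be improved. The second statement below applies to Bourgain's theorem as well.

\begin{theorem}
\label{sharp-thm}
{\em (a)} There are a constant $c > 0$ and an admissible Bloch function $u$ on $\D$ such that for every $0 < \eps < 1$, the set of $\xi \in \partial \D$ with
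$$
\sup_{0 < s < 1} \biggl( u(s\xi) + \eps \int_0^s |\nabla u(t\xi)| \, dt \biggr) < \infty
$$
has dimension at most $1 - c\eps^2$.

{\em (b)} Let $\Phi$ be a gauge function such that $\Phi(t) = O(t^s)$ as $t \to 0$, for every $s < 1$. Then there is a conformal map $f$ of $\D$, with $f'$ bounded, for which $\mathcal A(f)$ has Hausdorff $\Phi$-measure zero.
\end{theorem}

\item {\bf The method.} Our argument resembles the two steps by which geodesic rays are produced in \cite[Sections 3 and 4]{IN}. There, one first averages $u = \log v$ over the bottom of a Carleson square to find a sub-square on which $u$ has dropped, and then one nests these sub-squares. The drop comes from Green's identity. It is quadratic in $\delta|\nabla u|$, which is why a lower bound for the derivative is needed, and it vanishes if $u$ is harmonic.

We average instead with respect to a measure adapted to $u$, for which the drop is {\em linear} in $\delta |\nabla u|$. The use of an adapted measure is Bourgain's idea, and the construction of such a measure by perturbing the Poisson semigroup appears in \cite{MH, MR2, FMR}. Those arguments need the function to be bounded below. Here, an exponential weight yields a maximal inequality along a Markov chain without this assumption. Reversing time transfers the inequality from the chain to the radius. The nesting step is a stopping time construction of a kind familiar from \cite{makarov}.
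\end{enumerate}

\section{Preliminary observations}

In Sections 2--5, we fix a starlike Lipschitz domain $\Omega$ and an admissible function $u$. Unless stated otherwise, constants, including those implicit in $\lesssim$ and $\asymp$, depend only on $\Omega$. Note that $\delta(r\xi) \asymp 1 - r$ for $\xi \in \partial \Omega$ and $0 \le r < 1$.

Let $\sigma$ be the surface measure on $\partial \Omega$, let $\omega^z$ be the harmonic measure as seen from $z$, and set $\omega = \omega^0$. The kernel function $K(z, \zeta) = (d\omega^z/d\omega)(\zeta)$ is positive and continuous on $\Omega \times \partial \Omega$. It is harmonic in $z$, and $K(0, \zeta) = 1$. We use four classical facts:
\begin{enumerate}
\item[I.] $\omega(\Delta(\xi, 2t)) \lesssim \omega(\Delta(\xi, t))$ for $\xi \in \partial \Omega$ and $t > 0$.

\item[II.] $K(r\xi, \zeta') \lesssim K(r\xi, \zeta)$ whenever $\xi, \zeta, \zeta' \in \partial \Omega$ and $|\zeta - \zeta'| \le 4(1-r)$.

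\item[III.] There is an $0 < \alpha \le 1$ such that, with $t = 1 - r + |\xi - \zeta|$,
$$
K(r\xi, \zeta) \lesssim \Bigl( \frac{1-r}{t} \Bigr)^{\alpha} \frac{1}{\omega(\Delta(\xi, t))}.
$$

\item[IV.] $\omega(E) \lesssim \sigma(E)^{1/2}$ for every Borel set $E \subset \partial \Omega$.
\end{enumerate}
For Facts I--III, see \cite[Section 4]{JK}. Fact II is a form of the change of pole estimate, which says that $\omega^z(\Delta')/\omega(\Delta') \asymp \omega^z(\Delta)/\omega(\Delta)$ if $\Delta' \subset \Delta$ are surface balls whose radii are small compared to $\delta(z)$. Fact IV follows from Dahlberg's theorem \cite{dahlberg} that $d\omega/d\sigma \in L^2(\sigma)$. In the disk or the ball, all four can be read off from the Poisson kernel.

Projecting the dyadic subdivisions of the faces of a cube radially onto $\partial \Omega$, we obtain nested Borel partitions $\mathcal D_k$, $k \ge 0$, of $\partial \Omega$. We call their elements {\em cubes}. Each $Q \in \mathcal D_k$ has a center $\xi_Q$ with
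$$
\Delta(\xi_Q, c \, 2^{-k}) \subset Q \subset \Delta(\xi_Q, C \, 2^{-k}).
$$
We write $Q_k(\xi)$ for the cube of generation $k$ which contains $\xi$. For $0 \le j < k$, let
$$
r_k = 1 - 2^{-k}, \qquad P_{j,k}(\xi, \zeta) = K \Bigl( \frac{r_j}{r_k} \, \xi, \zeta \Bigr).
$$
Observe that $2^{-j-1} \le 1 - r_j/r_k \le 2^{-j}$. For $k \ge 0$, we abbreviate $P_k = P_{k,k+1}$ and set
$$
\rho_k(\xi, \zeta) = 1 + 2^k |\xi - \zeta|, \qquad \beta = \alpha/4.
$$

\begin{lemma}
\label{kernels}
For $0 \le i < j < k$, we have
$$
\int P_{i,j}(\xi, \eta) P_{j,k}(\eta, \zeta) \, d\omega(\eta) = P_{i,k}(\xi, \zeta).
$$
For $k \ge 0$, we have $\int P_k \, d\omega = 1$ and $\int \rho_k^{3\beta} P_k \, d\omega \lesssim 1$, where the integrals may be taken in either variable.
\end{lemma}

\begin{proof}
The function $z \mapsto K((r_j/r_k) z, \zeta)$ is harmonic near $\overline{\Omega}$, so it is the Poisson integral of its boundary values $P_{j,k}(\cdot, \zeta)$. Evaluating at $z = (r_i/r_j) \xi$ gives the first identity. In the same way, evaluating at $z = 0$ shows that $P_k$ has integral 1 in the first variable. In the second variable, it is the density of a harmonic measure. Finally, by Facts I and III, the integral of $P_k$ over $\{ 2^l \le \rho_k < 2^{l+1} \}$ in either variable is $\lesssim 2^{-\alpha l}$.
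\end{proof}

\begin{lemma}
\label{lipschitz}
If $r, s \in [0,1)$ and $1-r, \, 1-s \in [2^{-k-1}, 2^{-k+1}]$, then
$$
|u(r\xi) - u(s\zeta)| \lesssim 1 + \log \rho_k(\xi, \zeta), \qquad \xi, \zeta \in \partial \Omega.
$$
\end{lemma}

\begin{proof}
Let $j \in [0,k]$ be the largest integer with $|\xi - \zeta| \le 2^{1-j}$, so that $k - j \le \log_2 \rho_k(\xi, \zeta)$. Move radially from $r\xi$ to $r_j \xi$, then to $r_j \zeta$ along a path of length $\lesssim 2^{-j}$ in $r_j \partial \Omega$, and then radially to $s\zeta$. The integral of $1/\delta$ along the way is $\lesssim 1 + k - j$.
\end{proof}

We measure the change of $u$ from one level to the next by
$$
g_k(\xi, \zeta) = u(r_{k+1} \zeta) - u(r_k \xi), \qquad D_k(\xi) = \int |g_k(\xi, \zeta)| \, P_k(\xi, \zeta) \, d\omega(\zeta).
$$
By the two lemmas above, $|g_k| \lesssim 1 + \log \rho_k$ and $D_k \lesssim 1$. An admissible function is superharmonic, so
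\begin{equation}
\label{eq:super}
\int g_k(\xi, \zeta) \, P_k(\xi, \zeta) \, d\omega(\zeta) \le 0.
\end{equation}
For $Q \in \mathcal D_k$ with $k \ge 1$, let
$$
G(Q) = 2^{-k} \sup \bigl\{ |\nabla u(r\xi)| \, : \, \xi \in Q, \ r_{k-1} \le r \le r_k \bigr\}.
$$
Then $G(Q) \lesssim 1$ and
\begin{equation}
\label{eq:G}
\int_{r_{k-1}}^{r_k} |\nabla u(t\xi)| \, dt \le G(Q_k(\xi)).
\end{equation}

\begin{lemma}
\label{gradient}
For every $N > 0$, there is a $c = c(\Omega, N) > 0$ such that $D_k(\xi) \ge c \, G(Q)$ whenever $k \ge 1$, $Q \in \mathcal D_k$, $\xi \in \partial \Omega$ and $\dist(\xi, Q) \le N 2^{-k}$.
\end{lemma}

\begin{proof}
In this proof, constants may depend on $N$. Let $z = r\xi'$ with $\xi' \in Q$ and $r_{k-1} \le r \le r_k$, and set $y = z/r_{k+1}$. Since $\delta(y) \asymp 2^{-k}$ and $|y - \xi| \lesssim 2^{-k}$, Harnack's inequality gives
$$
|\nabla_y K(y, \zeta)| \lesssim 2^k K(y, \zeta) \lesssim 2^k P_k(\xi, \zeta).
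$$
Hence, any function $\varphi$ which is harmonic near $\overline \Omega$ satisfies
\begin{equation}
\label{eq:grad}
|\nabla \varphi(y)| \lesssim 2^k \int |\varphi(\zeta)| \, P_k(\xi, \zeta) \, d\omega(\zeta).
\end{equation}
If $u$ is harmonic, we take $\varphi(x) = u(r_{k+1} x) - u(r_k \xi)$ and get $|\nabla u(z)| \lesssim 2^k D_k(\xi)$.

If $v = e^u$ is harmonic, we take $\varphi(x) = v(r_{k+1} x)/v(r_k \xi) - 1$. Its boundary values $e^{g_k(\xi, \cdot)} - 1$ have mean zero with respect to $P_k(\xi, \cdot) \, d\omega$. Therefore,
$$
\int |e^{g_k} - 1| \, P_k \, d\omega \, = \, 2 \int (1 - e^{g_k})^+ P_k \, d\omega \, \le \, 2 D_k(\xi).
$$
As $v(z) \asymp v(r_k \xi)$, we again obtain $|\nabla u(z)| \lesssim 2^k D_k(\xi)$ from (\ref{eq:grad}).
\end{proof}

\section{An adapted measure}
\label{sec:measure}

In this section, we construct a measure $\mu$ on $\partial \Omega$ which favours the directions in which $u$ decreases, but does not differ much from the harmonic measure. From now on, $\eps > 0$ is smaller than a constant depending only on $\Omega$. No constant below depends on $\eps$.

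Let $\psi(x) = e^{-\eps x} (1 - \eps \sgn x)$ and define
$$
Z_k(\xi) = \int \psi(g_k(\xi, \zeta)) \, P_k(\xi, \zeta) \, d\omega(\zeta), \qquad w_k(\xi, \zeta) = \frac{\psi(g_k(\xi, \zeta))}{Z_k(\xi)}.
$$
Since $|g_k| \lesssim 1 + \log \rho_k$, for small $\eps$ we have
$$
|\psi(g_k) - 1| \, \le \, \eps + 2\eps |g_k| e^{\eps |g_k|} \, \lesssim \, \eps \rho_k^{\beta}.
$$
By Lemma \ref{kernels}, $|Z_k - 1| \lesssim \eps$. Consequently,
\begin{equation}
\label{eq:weights}
w_k > 0, \qquad |w_k - 1| \lesssim \eps \rho_k^{\beta}, \qquad \int w_k(\xi, \zeta) P_k(\xi, \zeta) \, d\omega(\zeta) = 1.
\end{equation}

Let $X_0, X_1, \dots$ be the Markov chain on $\partial \Omega$ for which $X_0$ has law $\omega$ and, given $X_k = \xi$, the point $X_{k+1}$ has law $w_k(\xi, \cdot) P_k(\xi, \cdot) \, d\omega$. We write $\mathcal F_k$ for the $\sigma$-algebra generated by $X_0, \dots, X_k$. The law of $X_k$ is $h_k \, d\omega$, where
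$$
h_0 = 1, \qquad h_{k+1}(\zeta) = \int h_k(\xi) \, w_k(\xi, \zeta) P_k(\xi, \zeta) \, d\omega(\xi).
$$

\begin{lemma}
\label{densities}
There are constants $A, c, C > 0$ such that for all $k \ge 0$ and $\zeta, \zeta' \in \partial \Omega$,
\begin{align}
\label{eq:slow}
h_k(\zeta') & \le A \, \rho_k(\zeta, \zeta')^{\beta} \, h_k(\zeta), \\
\label{eq:lower}
h_{k+1}(\zeta) & \ge c \, h_k(\zeta), \\
\label{eq:L2}
\int h_k^2 \, d\omega & \le (1 + C\eps^2)^k.
\end{align}
\end{lemma}

\begin{proof}
Let $C_0 \ge 1$ be the constant in Fact II. We take $A = 2C_0$ and prove (\ref{eq:slow}) by induction, the case $k = 0$ being trivial. Write
$$
P_{j,k}^* h(\zeta) = \int h(\xi) P_{j,k}(\xi, \zeta) \, d\omega(\xi), \qquad P_i^* = P_{i,i+1}^*.
$$
Suppose that (\ref{eq:slow}) holds for all indices $i < k$. For such an $i$, Lemma \ref{kernels} and Jensen's inequality give
$$
P_i^* h_i(\zeta) \, \ge \, \frac{h_i(\zeta)}{A} \int \rho_i^{-\beta} P_i(\xi, \zeta) \, d\omega(\xi) \, \gtrsim \, \frac{h_i(\zeta)}{A},
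$$
while by (\ref{eq:weights}),
$$
|h_{i+1}(\zeta) - P_i^* h_i(\zeta)| \, \lesssim \, \eps A \, h_i(\zeta) \int \rho_i^{2\beta} P_i(\xi, \zeta) \, d\omega(\xi) \, \lesssim \, \eps A \, h_i(\zeta).
$$
If $\eps$ is small, independently of $i$ and $k$, it follows that
$$
e^{-\beta/4} P_i^* h_i \, \le \, h_{i+1} \, \le \, e^{\beta/4} P_i^* h_i.
$$
In particular, (\ref{eq:lower}) will follow from (\ref{eq:slow}). Iterating with the help of Lemma \ref{kernels}, we get
$$
e^{-\beta(k-j)/4} P_{j,k}^* h_j \, \le \, h_k \, \le \, e^{\beta(k-j)/4} P_{j,k}^* h_j, \qquad 0 \le j < k.
$$
Given $\zeta$ and $\zeta'$, let $j \in [0, k-1]$ be the largest integer with $|\zeta - \zeta'| \le 2^{1-j}$. Then $k - j \le 1 + \log_2 \rho_k(\zeta, \zeta')$. By Fact II, $P_{j,k}(\xi, \zeta') \le C_0 P_{j,k}(\xi, \zeta)$ for every $\xi$. Hence,
$$
\frac{h_k(\zeta')}{h_k(\zeta)} \, \le \, C_0 \, e^{\beta(k-j)/2} \, \le \, 2C_0 \, \rho_k(\zeta, \zeta')^{\beta},
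$$
which completes the induction.

To prove (\ref{eq:L2}), recall that $P_k$ has integral 1 in the first variable. By the Cauchy--Schwarz inequality,
$$
h_{k+1}(\zeta)^2 \le \int h_k(\xi)^2 \, w_k(\xi, \zeta)^2 P_k(\xi, \zeta) \, d\omega(\xi).
$$
We now integrate in $\zeta$ and use $\int w_k^2 P_k \, d\omega(\zeta) = 1 + \int (w_k - 1)^2 P_k \, d\omega(\zeta) \le 1 + C\eps^2$.
\end{proof}

The next lemma says that the chain stays close to a radius, even if we prescribe its endpoint.

\begin{lemma}
\label{tracking}
The limit $X_\infty = \lim X_k$ exists almost surely. There is a constant $N$ such that the events $\mathcal E_k = \{ |X_k - X_\infty| \le N 2^{-k} \}$ satisfy
$$
\Prob(\mathcal E_k \mid X_k) \ge \frac{9}{10} \qquad \text{and} \qquad \Prob(\mathcal E_k \mid X_\infty) \ge \frac{9}{10}, \qquad k \ge 0.
$$
\end{lemma}

\begin{proof}
Set $J_i = \rho_i(X_i, X_{i+1})^{\beta}$. By (\ref{eq:weights}) and Lemma \ref{kernels}, $\E(J_i \mid \mathcal F_i) \lesssim 1$. Thus $\sum |X_{i+1} - X_i|^{\beta}$ has finite expectation. As $\beta \le 1$, the chain converges and
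\begin{equation}
\label{eq:tail}
\bigl( 2^k |X_k - X_\infty| \bigr)^{\beta} \le \sum_{i \ge k} 2^{-\beta(i-k)} J_i.
\end{equation}
The first estimate now follows from Markov's inequality.

For the second estimate, we run the chain backwards. Given $X_{i+1} = \zeta$ and all the later positions, the density of $X_i$ with respect to $\omega$ is
$$
\frac{h_i(\xi) \, w_i(\xi, \zeta) P_i(\xi, \zeta)}{h_{i+1}(\zeta)} \, \lesssim \, \rho_i(\xi, \zeta)^{2\beta} P_i(\xi, \zeta),
$$
by (\ref{eq:weights}), (\ref{eq:slow}) and (\ref{eq:lower}). Lemma \ref{kernels} then gives $\E(J_i \mid X_{i+1}, X_{i+2}, \dots) \lesssim 1$. Since $X_\infty$ is a function of $X_{i+1}, X_{i+2}, \dots$, we have $\E(J_i \mid X_\infty) \lesssim 1$. We conclude using (\ref{eq:tail}) as before.
\end{proof}

We define $\mu$ to be the law of $X_\infty$. For $Q \in \mathcal D_k$, let $Q^* = \{ \xi \in \partial \Omega : \dist(\xi, Q) \le N 2^{-k} \}$.

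\begin{lemma}
\label{mu}
For every $Q \in \mathcal D_k$,
\begin{equation}
\label{eq:mu-Q}
\mu(Q) \, \asymp \, \Prob(X_k \in Q^*) \, \asymp \, \int_Q h_k \, d\omega \, > \, 0.
\end{equation}
If $U$ is a union of cubes in $\mathcal D_k$, then
\begin{equation}
\label{eq:mu-U}
\mu(U) \lesssim 2^{C \eps^2 k} \, \sigma(U)^{1/4}.
\end{equation}
\end{lemma}

\begin{proof}
By (\ref{eq:slow}) and Fact I, the second and third quantities in (\ref{eq:mu-Q}) are comparable to $h_k(\xi_Q) \, \omega(Q)$. Lemma \ref{tracking} shows that
$$
\tfrac{9}{10} \, \mu(Q) \, \le \, \Prob(X_\infty \in Q, \ \mathcal E_k) \, \le \, \Prob(X_k \in Q^*).
$$
For the reverse bound, choose a constant $l$ so large that $\Delta(\xi_Q, (N+1) 2^{-k-l}) \subset Q$ for all $k$ and $Q \in \mathcal D_k$. By Lemma \ref{tracking}, (\ref{eq:slow}), (\ref{eq:lower}) and Fact I,
$$
\mu(Q) \, \ge \, \tfrac{9}{10} \, \Prob \bigl( X_{k+l} \in \Delta(\xi_Q, 2^{-k-l}) \bigr) \, \gtrsim \, h_{k+l}(\xi_Q) \, \omega(Q) \, \gtrsim \, h_k(\xi_Q) \, \omega(Q).
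$$
This proves (\ref{eq:mu-Q}). It follows that $\mu(U) \lesssim \| h_k \|_{L^2(\omega)} \, \omega(U)^{1/2}$, so (\ref{eq:mu-U}) is a consequence of (\ref{eq:L2}) and Fact IV.
\end{proof}

\section{Descent}

In this section, we show that $u$ descends along most radii with respect to $\mu$. We begin with the corresponding statement for the chain. Let
$$
S_k = u(r_k X_k) + \frac{\eps}{4} \sum_{i < k} D_i(X_i), \qquad S_j^* = \sup_{k \ge j} \, (S_k - S_j) \ge 0.
$$

\begin{lemma}
\label{supermartingale}
The sequence $e^{\eps S_k}$ is a supermartingale, and $\E(S_j^* \mid \mathcal F_j) \le 1/\eps$.
\end{lemma}

\begin{proof}
Fix $\xi$. All integrals in this proof are taken in $\zeta$. Let $B = \int (1 - \eps \sgn g_k) P_k \, d\omega$, so that $0 < B \le 2$. Using $e^{-x} \ge 1 - x$ and (\ref{eq:super}), we find that
$$
Z_k \, \ge \, \int (1 - \eps g_k)(1 - \eps \sgn g_k) P_k \, d\omega \, = \, B - \eps \int g_k P_k \, d\omega + \eps^2 D_k \, \ge \, B + \eps^2 D_k.
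$$
Since $\eps^2 D_k \le 1$ for small $\eps$,
$$
\int e^{\eps g_k} w_k P_k \, d\omega \, = \, \frac{B}{Z_k} \, \le \, \frac{1}{1 + \eps^2 D_k/2} \, \le \, e^{-\eps^2 D_k/4}.
$$
This says that $\E(e^{\eps (S_{k+1} - S_k)} \mid \mathcal F_k) \le 1$. By the maximal inequality for positive supermartingales, $\Prob(S_j^* > x \mid \mathcal F_j) \le e^{-\eps x}$ for $x > 0$. It remains to integrate in $x$.
\end{proof}

Let $0 < c_1 \le 1$ be the constant which Lemma \ref{gradient} provides for the number $N$ in Lemma \ref{tracking}, and set $b = c_1/8$. For $Q \in \mathcal D_k$, we define
$$
W(Q) = u(r_k \xi_Q) + b \eps \sum_{i=1}^{k} G(Q_i(\xi_Q)).
$$
By Lemma \ref{lipschitz} and the bound $G \lesssim 1$, there is a constant $C_1$ such that
\begin{equation}
\label{eq:steps}
|W(Q') - W(Q)| \le C_1 \qquad \text{if $Q'$ is a child of $Q$.}
\end{equation}

\begin{lemma}
\label{descent}
For every $Q \in \mathcal D_j$,
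$$
\int_Q \, \sup_{k \ge j} \, \bigl( W(Q_k(\xi)) - W(Q) \bigr) \, d\mu(\xi) \, \lesssim \, \frac{\mu(Q)}{\eps}.
$$
\end{lemma}

\begin{proof}
Write $Q_i = Q_i(X_\infty)$. Fix $k > j$, and let
$$
Y = u(r_k \xi_{Q_k}) - u(r_j \xi_{Q_j}), \qquad \mathcal E = \mathcal E_j \cap \mathcal E_k.
$$
On $\mathcal E$, the difference between $Y$ and $u(r_k X_k) - u(r_j X_j)$ is bounded, by Lemma \ref{lipschitz}. On $\mathcal E_i$, we have $D_i(X_i) \ge c_1 G(Q_i)$, by Lemma \ref{gradient}. Since $S_k - S_j \le S_j^*$, it follows that
$$
\mathbf 1_{\mathcal E} \, Y + \frac{c_1 \eps}{4} \sum_{j < i < k} \mathbf 1_{\mathcal E \cap \mathcal E_i} \, G(Q_i) \, \le \, \mathbf 1_{\mathcal E_j} S_j^* + C \, \mathbf 1_{\mathcal E}.
$$
The quantities $Y$ and $G(Q_i)$ are functions of $X_\infty$. By Lemma \ref{tracking},
$$
\Prob(\mathcal E \mid X_\infty) \ge \tfrac{8}{10}, \qquad \Prob(\mathcal E \cap \mathcal E_i \mid X_\infty) \ge \tfrac{7}{10}.
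$$
We take the conditional expectation given $X_\infty$ and divide by $\Prob(\mathcal E \mid X_\infty)$. After adding the bounded term with $i = k$, we arrive at
$$
W(Q_k) - W(Q_j) \, \le \, \tfrac{5}{4} \, \E \bigl( \mathbf 1_{\mathcal E_j} S_j^* \mid X_\infty \bigr) + C.
$$
The right hand side does not depend on $k$, so it also bounds the supremum over $k \ge j$. We integrate over the event $\{X_\infty \in Q\}$. On its intersection with $\mathcal E_j$, we have $X_j \in Q^*$. Lemmas \ref{supermartingale} and \ref{mu} therefore give
$$
\E \bigl( \mathbf 1_{\{X_\infty \in Q\}} \mathbf 1_{\mathcal E_j} S_j^* \bigr) \, \le \, \E \bigl( \mathbf 1_{\{X_j \in Q^*\}} S_j^* \bigr) \, \le \, \frac{\Prob(X_j \in Q^*)}{\eps} \, \lesssim \, \frac{\mu(Q)}{\eps},
$$
which proves the lemma.
\end{proof}

\section{Nested cubes}

In this section, we iterate Lemma \ref{descent} to prove Theorem \ref{main-thm}, and then deduce its consequences.

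\begin{proof}[Proof of Theorem \ref{main-thm}]
It suffices to prove the theorem with $b\eps$ in place of the factor $\eps$ in front of the integral, since $b$ depends only on $\Omega$. Choose a cube $T_0 \in \mathcal D_{k_0}$ whose closure lies in $\Delta(\xi_0, t_0)$, with $2^{-k_0} \le t_0 \lesssim 2^{-k_0}$. Set $L = \eps^{-2}$.

We call $T_0$ the {\em stopping cube} of order 0. Given a stopping cube $T$ of order $m$, consider the maximal cubes $Q \subset T$ with $|W(Q) - W(T)| > L$. Those with $W(Q) < W(T) - L$ are declared to be stopping cubes of order $m+1$. The others are {\em discarded}. By Lemma \ref{descent} and Markov's inequality, the cubes discarded at this step have total $\mu$-measure at most $C \eps \, \mu(T) \le \mu(T)/2$. By (\ref{eq:steps}), a stopping cube of order $m$ has generation at least $mL/C_1$. Its generation is also at least $k_0 + m$.

We define measures $\nu_m$ of total mass $\mu(T_0)$, starting from $\nu_0 = \mu|_{T_0}$. To pass from $\nu_m$ to $\nu_{m+1}$, we do the following in each stopping cube $T$ of order $m$: we remove the mass on the discarded cubes, and multiply the rest by the constant which restores the mass of $T$. Outside of these stopping cubes, nothing is changed. By induction, $\nu_m$ is a multiple of $\mu$ on each stopping cube of order $m$. The constants are therefore at most 2, and $\nu_m \le 2^m \mu$.

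Suppose that $U$ is a union of cubes in $\mathcal D_k$. If $m \ge C_1 k/L$, then every stopping cube of order $m$ is either contained in $U$ or disjoint from it, so $\nu_{m+1}(U) = \nu_m(U)$. Together with (\ref{eq:mu-U}), this shows that
\begin{equation}
\label{eq:nu}
\nu_m(U) \, \le \, 2^{1 + C_1 \eps^2 k} \mu(U) \, \lesssim \, 2^{C_2 \eps^2 k} \, \sigma(U)^{1/4}, \qquad m \ge 0,
\end{equation}
for some constant $C_2$.

\medskip

\noindent {\bf Claim.} There is a constant $C_3$ such that $\nu_m$ is carried by the set $E_m$ of points $\xi \in \overline{T_0}$ with
$$
u(s\xi) - u(r\xi) + b\eps \int_r^s |\nabla u(t\xi)| \, dt \, \le \, 2L + C_3, \qquad 1 - t_0 \le r < s \le r_{k_0 + m}.
$$

\noindent {\bf Proof of the claim.} The measure $\nu_m$ is carried by the points $\xi \in T_0$ which were not discarded in the first $m$ steps. Fix such a point. For $k_0 \le k \le k_0 + m$, let $T(k)$ be the smallest stopping cube which contains $Q_k(\xi)$. By construction, $|W(Q_k(\xi)) - W(T(k))| \le L$, and $W(T(k))$ is non-increasing in $k$. Hence,
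$$
W(Q_k(\xi)) - W(Q_j(\xi)) \le 2L, \qquad k_0 \le j \le k \le k_0 + m.
$$
If $r \ge r_{k_0}$, we choose $j < k$ with $r_j \le r < r_{j+1}$ and $r_{k-1} < s \le r_k$, and the desired inequality follows from (\ref{eq:G}) and Lemma \ref{lipschitz}. The remaining range costs only a constant, since the integral of $|\nabla u(t\xi)|$ over $[1 - t_0, r_{k_0}]$ is bounded. This proves the claim.

\medskip

The sets $E_m$ are compact and decreasing. Every point of $E = \bigcap E_m$ satisfies the required inequality, so it remains to show that $\dim E \ge n - 1 - 4C_2 \eps^2$.

Suppose instead that $\mathcal H^{d}(E) = 0$ for some $0 < d < n - 1 - 4C_2\eps^2$, and let $k_1$ be a large integer. Cover $E$ by finitely many small open balls, and replace each ball by the boundedly many cubes of comparable size which meet it. In this way, we obtain sets $U_k$, $k \ge k_1$, such that $U_k$ is a union of at most $2^{kd}$ cubes in $\mathcal D_k$ and $\bigcup U_k$ contains a neighbourhood of $E$ in $\partial \Omega$. By compactness, $\bigcup U_k$ contains $E_m$ for some $m$. By the claim and (\ref{eq:nu}),
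$$
\mu(T_0) \, \le \, \sum_{k \ge k_1} \nu_m(U_k) \, \lesssim \, \sum_{k \ge k_1} 2^{k (4C_2 \eps^2 + d - n + 1)/4}.
$$
Letting $k_1 \to \infty$, we get $\mu(T_0) = 0$, which contradicts (\ref{eq:mu-Q}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{anderson-thm} and Corollaries \ref{bloch-cor} and \ref{positive-cor}]
Let $\varphi = \kappa u$, where $\kappa > 0$ and $u$ is admissible. Suppose that $\xi$ satisfies (\ref{eq:main}). Fix $r \ge 1 - t_0$ and set $V(s) = \int_r^s |\nabla \varphi(t\xi)| \, dt$. Then
$$
\int_r^1 e^{\varphi(s\xi)} |\nabla \varphi(s\xi)| \, ds \, \le \, e^{\varphi(r\xi) + C\kappa/\eps^2} \int_r^1 e^{-\eps V(s)} V'(s) \, ds \, \le \, \frac{e^{C\kappa/\eps^2}}{\eps} \, e^{\varphi(r\xi)}.
$$
By Theorem \ref{main-thm}, this holds on a subset of $\Delta(\xi_0, t_0)$ of dimension at least $n - 1 - C\eps^2$. Letting $\eps \to 0$ gives the statements about full dimension. Taking $t_0 = 1$ and $C\eps^2 \le \eta$ gives the uniform bounds.

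For Corollary \ref{bloch-cor}, we take $\varphi$ to be the given Bloch function. For Corollary \ref{positive-cor}, we take $\varphi = \log v$ and $\kappa = 1$. For Theorem \ref{anderson-thm}, we take $\varphi = \log |f'|$, so that $e^{\varphi} |\nabla \varphi| = |f''|$. In this case, Koebe's estimate $(1-|z|^2) |f''/f'| \le 6$ allows us to take $\kappa = 3$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{selfmap-cor}]
After pre-composing $F$ with an automorphism of the disk, we may assume that $z = 0$. The function $v = \re \frac{1+F}{1-F}$ is positive and harmonic, and $u = \log v$ satisfies
$$
|\nabla u| = \frac{2|F'|}{1-|F|^2}, \qquad |u(z_1) - u(z_2)| \le d_h(F(z_1), F(z_2)).
$$
The corollary is now immediate from Theorem \ref{main-thm} with $t_0 = 1$.
\end{proof}

\section{Lacunary series}

In this section, we prove Theorem \ref{sharp-thm}. Let $|E|$ denote the normalized length of a set $E \subset \partial \D$. We consider
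$$
p_k(z) = \sum_{i=1}^k z^{16^i}, \qquad J_k = \bigl[ e^{-1/8}, \, e^{-16^{-k}} \bigr],
$$
and write $p = \lim p_k$. We need two standard estimates.

First, if $1 \le i \le k$ and $16^{-i} \le \log(1/|z|) \le 2 \cdot 16^{-i}$, then
$$
|z p_k'(z)| \, \ge \, 16^i \biggl( e^{-2} - \sum_{l \ge 1} 16^{-l} - \sum_{l \ge 1} 16^l e^{-16^l} \biggr) \, \ge \, 16^{i-1}.
$$
The same is true for $p$. Integrating over these $k$ disjoint annuli, we get
\begin{equation}
\label{eq:lac1}
\int_{J_k} |p_k'(r\xi)| \, dr \ge \frac{k}{16}, \qquad \int_{J_k} |p'(r\xi)| \, dr \ge \frac{k}{16}, \qquad \xi \in \partial \D.
\end{equation}
Second, $e^{\lambda x} \le \cosh \lambda + x \sinh \lambda$ for $|x| \le 1$, and Riesz products have mean 1. Thus, for $|\tau| = 1$, the mean of $\exp(\lambda \re \tau p_k)$ over the unit circle is at most $(\cosh \lambda)^k \le e^{k\lambda^2/2}$. By Markov's inequality,
\begin{equation}
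\label{eq:lac2}
\bigl| \{ \re \tau p_k \ge x \} \bigr| \le e^{-x^2/(2k)}, \qquad x > 0.
\end{equation}

\begin{proof}[Proof of Theorem \ref{sharp-thm} {\em (a)}]
Let $u$ be a positive multiple of the Bloch function $\re p$, small enough to be admissible. For $s = e^{-16^{-k}}$, we have $p(s\xi) = p_k(\xi) + O(1)$. If the supremum in the statement is finite, then (\ref{eq:lac1}) shows that $\re p_k(\xi) \le -\eps k/20$ for all large $k$. On an arc of length $16^{-k}$, the polynomial $p_k$ varies by $O(1)$. Hence, by (\ref{eq:lac2}), for large $k$ the set $\{ \re p_k \le -\eps k/20 \}$ can be covered by $O(16^k e^{-c\eps^2 k})$ such arcs, where $c > 0$ is an absolute constant. The dimension of the set in question is therefore at most $1 - c\eps^2/\log 16$.
\end{proof}

For the second part, we truncate $p_k$ to obtain a small function which has definite variation in most directions.

\begin{lemma}
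\label{block}
For every $0 < a < 1$, there is an $s < 1$ with the following property. For all large $k$, there are a function $H$, analytic near $\overline \D$ with $|H| \le a$ on $\D$, and a set $T \subset \partial \D$, covered by at most $16^{sk}$ arcs of length $16^{-k}$, such that
$$
\int_{J_k} |H'(r\xi)| \, dr \ge \frac{1}{2}, \qquad \xi \in \partial \D \setminus T.
$$
\end{lemma}

\begin{proof}
Let $q = 32 p_k/k$. Then $|q| \le 32$ on $\D$, and $\int_{J_k} |q'(r\xi)| \, dr \ge 2$ for every $\xi$. By (\ref{eq:lac2}), we have $|\{ |q| > a \}| \le 4 e^{-c a^2 k}$ with an absolute constant $c > 0$. Let $\Theta$ be the outer function with $\Theta(0) > 0$ and $|\Theta| = \min(1, a/|q|)$ on the unit circle. Then
$$
\| 1 - \Theta \|_2^2 \, \le \, 2(1 - \Theta(0)) \, \le \, 2 \log \frac{1}{\Theta(0)} \, \le \, 8 e^{-c a^2 k} \log \frac{32}{a}.
$$
The function $H_0 = q \Theta$ satisfies $|H_0| \le a$. Set
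$$
Y(\xi) = \int_{J_k} |(q - H_0)'(r\xi)| \, dr, \qquad T = \{ Y \ge 1 \}.
$$
The $L^2$ mean of $(q - H_0)'$ over the circle of radius $r$ is at most $\|q - H_0\|_2/(1-r)$. By Minkowski's inequality, $\|Y\|_2 \lesssim k \| 1 - \Theta \|_2$, and so
$$
|\{ Y > 1/2 \}| \le C(a) \, k^2 e^{-c a^2 k}.
$$
As $|q - H_0| \le 33$, Cauchy's estimates show that $Y$ is Lipschitz with constant $O(16^k)$. Thus, $Y > 1/2$ within distance $c' 16^{-k}$ of $T$, for an absolute constant $c' > 0$. It follows that $T$ can be covered by $C(a) \, k^2 e^{-c a^2 k} 16^k$ arcs of length $16^{-k}$. For large $k$, this number is at most $16^{sk}$, where $s < 1$ depends only on $a$.

Outside of $T$, we have $\int_{J_k} |H_0'(r\xi)| \, dr \ge 1$. We may therefore take $H(z) = H_0(\lambda z)$ with $\lambda < 1$ sufficiently close to 1.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp-thm} {\em (b)}]
We construct $F = \sum_{j \ge 1} F_j$, where $F_j(z) = H_j(z^{m_j})$. Here $H_j$, $T_j$ and $s_j$ are given by Lemma \ref{block} with $a = 2^{-j}$ and $k = k_j$. Write
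$$
I_j = \{ r \in (0,1) : r^{m_j} \in J_{k_j} \}, \qquad T_j' = \{ \xi \in \partial \D : \xi^{m_j} \in T_j \}.
$$
The left endpoint $e^{-1/(8m_j)}$ of $I_j$ does not depend on $k_j$. We start with $m_1 = 1$. At step $j \ge 2$, we first choose $m_j$ so large that:
\begin{itemize}
\item $I_j$ lies to the right of $I_{j-1}$;
\item $\int_{\min I_j}^1 |(F_1 + \dots + F_{j-1})'(r\xi)| \, dr \le 1/8$ for every $\xi \in \partial \D$;
\item for every analytic $H: \D \to \D$, the derivative of $H(z^{m_j})$ has modulus at most $2^{-j-3}$ on the disk $|z| \le \max I_{j-1}$.
\end{itemize}
Once $m_j$ is fixed, the hypothesis on $\Phi$ allows us to choose $k_j$ so large that
\begin{equation}
\label{eq:gauge}
m_j \, 16^{s_j k_j} \, \Phi \bigl( 16^{-k_j}/m_j \bigr) \le 2^{-j}.
\end{equation}
Clearly, $|F| \le 1$. If $\xi \notin T_j'$, then
$$
\int_{I_j} |F'(r\xi)| \, dr \, \ge \, \frac{1}{2} - \frac{1}{8} - \sum_{l > j} 2^{-l-3} \, \ge \, \frac{1}{4}.
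$$
The intervals $I_j$ are disjoint. Hence, if $F$ has finite variation along the radius which ends at $\xi$, then $\xi \in T_j'$ for all large $j$. The set $T_j'$ is covered by at most $m_j 16^{s_j k_j}$ arcs of length $16^{-k_j}/m_j$. By (\ref{eq:gauge}), the set of such $\xi$ has Hausdorff $\Phi$-measure zero.

Finally, let $f$ be a primitive of $2 + F$. Since $\re f' > 0$, the map $f$ is conformal. Its derivative is bounded and $f'' = F'$, so $\mathcal A(f)$ has Hausdorff $\Phi$-measure zero.
\end{proof}

\end{document}
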